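\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}

\newcommand\CC{\mathbb{C}}\newcommand\PP{\mathbb{P}}\newcommand\ZZ{\mathbb{Z}}
\newcommand\BB{\mathbb{B}}\newcommand\Gm{\mathbb{G}_m}\newcommand\bI{\mathbf{I}}
\newcommand\cA{\mathcal{A}}\newcommand\cB{\mathcal{B}}\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}\newcommand\cE{\mathcal{E}}\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}\newcommand\cH{\mathcal{H}}\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}\newcommand\cM{\mathcal{M}}\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}\newcommand\cP{\mathcal{P}}\newcommand\cQ{\mathcal{Q}}
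\newcommand\cR{\mathcal{R}}\newcommand\cT{\mathcal{T}}\newcommand\cV{\mathcal{V}}
\newcommand\cY{\mathcal{Y}}\newcommand\frt{\mathfrak{t}}\newcommand\frg{\mathfrak{g}}
\newcommand\dG{G^{\vee}}\newcommand\wt{\widetilde}\newcommand\sss{\subsubsection}
\newcommand\om{\omega}\newcommand\ph{\varphi}\newcommand\s{\sigma}
\newcommand\la{\lambda}\newcommand\ot{\otimes}\newcommand\bt{\boxtimes}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\QCoh}{QCoh}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\AJ}{AJ}\DeclareMathOperator{\Wt}{Wt}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\RHom}{RHom}

\title{Geometric Langlands for the affine Toda systems}
\author{Claude}
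\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a simple adjoint group $G$ of any type, we prove the de Rham geometric Langlands equivalence on $\PP^1$ with simple wild ramification at two points. It identifies the category of $D$-modules quantizing the affine Toda system of $G$ with quasi-coherent sheaves on the stack of $\dG$-connections having prescribed formal types of slope $1/h$ at $0$ and $\infty$. The equivalence intertwines Hecke functors with Wilson operators and is Whittaker normalized.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The affine Toda system and its quantization}
Let $G$ be a simple adjoint group over $\CC$ with rank $r$, Weyl group $W$ and Coxeter number $h$. The dual group $\dG$ is simply connected. Write $Z$ for its center, and $\Omega=\pi_1(G)=\Hom(Z,\Gm)$. Let $X=\PP^1-\{0,\infty\}$, with coordinate $t$.

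Let $\bI_0^+$ and $\bI^+_\infty$ be the pro-unipotent radicals of opposite Iwahori subgroups at $0$ and $\infty$. Fix additive characters $\psi_0,\psi_\infty$ of these groups which are nonzero on each affine simple root subgroup. They define a $\mathbb{G}_a$-torsor, hence a twisting, on
\[
\cY=\Bun_G(\bI_0^+,\bI_\infty^+)=\bigsqcup_{\om\in\Omega}\cY^\om .
\]
Let $\cC=\bigoplus_\om\cC^\om$ be the dg category of twisted $D$-modules on $\cY$. This is the automorphic category with simple supercuspidal ramification at $0$ and $\infty$. For $V\in\Rep(\dG)$ there is a Hecke functor $H_V:\cC\to\cC\ot D(X)$.

The twisted cotangent bundle of $\cY$ is the affine Toda system $\cM_G$ of Jin and Yun \cite{JY}. They identify the wrapped Fukaya category of its neutral component with coherent sheaves on a wild character variety, and they explain that this is a microlocal stand-in for a Langlands correspondence for $\cC$. Their theorem involves neither $D$-modules nor Hecke functors. In this paper we prove the correspondence itself.

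\subsection{Main results}

\sss{The spectral side}
View $\psi_0$ as an element of $\frg^*(\!(t)\!)dt$. Choose a generic character $\psi_0^\vee\in\frg^\vee(\!(t)\!)dt$ for $\dG$ with the same image in $\frg^*/\!/G=\frg^\vee/\!/\dG$. The formal connection $\nabla_0=d+\psi^\vee_0$ has slope $1/h$; it is the irregular singularity of the Frenkel--Gross connection \cite{FG}. Define $\nabla_\infty$ in the same way. Let $\Loc$ be the stack of $\dG$-connections on $X$ which are formally isomorphic to $\nabla_0$ at $0$ and to $\nabla_\infty$ at $\infty$. We will see that $\Loc=\cL\times BZ$ for a smooth variety $\cL$ of dimension $2r$. Each $V\in\Rep(\dG)$ gives a family of connections $\cV$ on $\Loc\times X$.

The Kostant section of $\cM_G$ lies over one point of $\cY^0$. The Whittaker object $\delta\in\cC^0$ is the simple twisted $D$-module supported at that point.

\begin{theorem}\label{th:main}
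There is an equivalence of dg categories
\[
\Phi:\QCoh(\Loc)\xrightarrow{\ \sim\ }\cC
\]
with the following properties.
\begin{enumerate}
\item There are isomorphisms $H_V(\Phi(\cG))\cong\Phi(\cG\ot\cV)$ in $\cC\ot D(X)$, natural in $\cG$ and $V$ and compatible with tensor products.
\item $\Phi(\cO_{\Loc})\cong\delta[-r]$.
\item For every $\s:\Spec\CC\to\Loc$, the object $\cK_\s=\Phi(\s_*\CC)$ is a holonomic $D$-module. It is a Hecke eigensheaf with eigenvalue $\s$, and on each component of $\cY$ it is irreducible of generic rank $|W|$.
\end{enumerate}
\end{theorem}

\sss{Finite modules}
The eigensheaves have a concrete description. We will realize $\cC^0$ as modules over a sheaf of algebras $\cD$ on a projective toric variety $\PP$. This sheaf restricts to differential operators on the open torus $T$. Call a $\cD$-module \emph{finite} if it is coherent over $\cO_\PP$. The eigenvalue equations of the quantum periodic Toda lattice form an $r$-dimensional family of finite modules.

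\begin{theorem}\label{th:finite}
The functor $\Phi$ identifies sheaves of finite length on $\cL$ with finite $\cD$-modules. In particular, $\s\mapsto\cK_\s|_{\cY^0}$ is a bijection between isomorphism classes of points of $\Loc$ and of simple finite $\cD$-modules.
\end{theorem}

\subsection{Connection with earlier work}
The unramified de Rham equivalence was proved in the series of papers beginning with \cite{GR}. We do not use it.

With irregular singularities much less is known. The Frenkel--Gross connection is rigid, and its eigensheaf is understood by \cite{HNY,Zhu}. The construction of Beilinson and Drinfeld \cite{BD} produces eigensheaves for opers, which in our situation depend on only $r$ parameters. Arinkin and Fedorov \cite{AF} proved a categorical equivalence for certain irregular connections of rank two on $\PP^1$, and related derived equivalences for noncommutative surfaces are due to Rains \cite{Ra}. For general groups there are the microlocal equivalences of \cite{JY} and \cite{BBAMY}. We know of no earlier de Rham equivalence outside type $A$ with irregular singularities and a spectral stack of positive dimension.

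Our tools have the following sources. In characteristic $p$, Langlands duality over smooth Hitchin fibers is due to Bezrukavnikov--Braverman \cite{BB} and Chen--Zhu \cite{CZ}, and our computation of Hecke functors modulo $p$ is modeled on \cite{BB}. Using $p$-supports to prove statements in characteristic zero goes back to \cite{BKK,BT,Bit}. Section \ref{s:eigen} adapts the argument of V.~Lafforgue and Zhu \cite{La,LZ}; compare \cite{AGKRRV}. The moduli space in \S\ref{s:kernel} is in the spirit of Simpson's $\Lambda$-modules \cite{Sim}. The last step follows the Fourier--Mukai criteria of Bondal--Orlov and Bridgeland \cite{Br}.

\subsection{Proof sketch}
We construct the kernel of $\Phi$ as the universal family over a moduli space of finite $\cD$-modules. The argument alternates between characteristic zero and characteristic $p$.

Modulo $p$, the sheaf $\cD$ is an Azumaya algebra on the Toda system, finite modules are supported on Hitchin fibers, and Hecke functors act by translations. This bounds the slopes of the connections produced by Hecke functors (\S\ref{s:modp}). Excursion operators then show that every simple finite module is an eigensheaf (\S\ref{s:eigen}).

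Taking the eigenvalue gives a rational map to $\cL$ from the component of the moduli space that contains the Toda equations. Reduction modulo $p$ shows that this map is birational, and that a module cannot escape to infinity while its eigenvalue stays bounded. In characteristic zero, a complete family of simple finite modules is constant. Together these facts extend the generic eigensheaf to a flat family over all of $\cL$ (\S\ref{s:kernel}).

It remains to prove that this family defines an equivalence (\S\ref{s:proof}). Since $\cL$ is not proper, the delicate point is that $\Phi$ preserves compact objects. We deduce this from the equality of the $p$-curvatures on the two sides, by passing to principal symbols.

\section{The two categories}\label{s:cat}

In this section we recall the geometry of the affine Toda system and use it to describe $\cC$ and $\Loc$.

\subsection{The affine Toda system}

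\sss{Notation}
Let $T\subset G$ be the maximal torus and $\Lambda=\mathbb{X}_*(T)$. Fix homogeneous generators $f_1,\dots,f_r$ of $\CC[\frt^*]^W$ with rational coefficients and degrees $d_1\le\dots\le d_r=h$. We trivialize $\om_X$ by $dt/t$.

Every $\om\in\Omega$ is represented by a loop that normalizes $\bI_0^+$ and fixes $\psi_0$. Hence the components of $\cY$, $\cM_G$ and $\cC$ are mutually isomorphic, and definitions made for the neutral component apply to all of them. Write $\cM$ for the neutral component of $\cM_G$.

We use the following results of \cite[\S\S2.2--2.8]{JY}.
\begin{enumerate}
\item $\cM$ is a smooth connected symplectic variety of dimension $2r$. Its points are Higgs bundles $(E,\ph)$ with
\begin{equation}\label{eq:inv}
f_i(\ph)=b_i\quad(i<r),\qquad f_r(\ph)=a_0t^{-1}+b_r+a_\infty t,
\end{equation}
where $a_0,a_\infty\in\CC^\times$ are fixed. The Hitchin map $b=(b_i):\cM\to\cA=\mathbb{A}^r$ is proper and flat.
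\item For each proper subset $J$ of the affine simple roots there is an open substack $\cY_J=N_J^-\backslash L_J/N_J\subset\cY^0$, where $L_J$ is a pseudo-Levi subgroup. Their union $\BB$ contains the image of $\cM$. At a point of $\cY^0-\BB$, the character of the automorphism group given by $(\psi_0,\psi_\infty)$ is nontrivial.
\item The preimage $\cT_J\subset\cM$ of $\cY_J$ is the Hamiltonian reduction of $T^*L_J$ by $N_J^-\times N_J$ at a regular character. It is affine. On $\cT_\varnothing=T\times\frt^*$, the function $b_i$ equals $f_i(\xi)$ plus terms of lower degree in $\xi\in\frt^*$.
\item There is a projective toric variety $\PP=\bigcup U_J$ with open orbit $U_\varnothing=T$, and a map $\BB\to\PP$ under which the affine chart $U_J$ has preimage $\cY_J$. The map $\cM\to\cA\times\PP$ is finite. Over $\cA\times T$ it is flat of degree $|W|$.
\item The Hitchin map has a Kostant section $\Sigma\subset\cM$, which is the preimage of a single point of $\cY^0$.
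\end{enumerate}

The fiber of $\cM_G$ over $b\in\cA$ is acted on by the group $\cP_b$ of torsors under the regular centralizer $J_b$ \cite[\S2.5]{JY}. As $G$ is adjoint, $J_b$ has connected fibers. Let $\wt X_b\to\PP^1$ be the cameral cover, normalized over $0$ and $\infty$. Its local monodromy at these two points is a Coxeter element. Let $\wt X_b^\circ\to X_b^\circ$ be its \'etale part.

\begin{lemma}\label{l:integral}
Every fiber $\cM_b$ of $\cM\to\cA$ is integral.
\end{lemma}
\begin{proof}
By the product formula \cite[\S2.5]{JY} and the density of regular points in affine Springer fibers \cite[\S3.10]{Ngo}, the $\cP_b$-orbit of the Kostant point is dense in the fiber of $\cM_G$. The Hitchin map is smooth along this orbit. The fibers are Cohen--Macaulay, so they are reduced.

The group $\pi_0(\cP_b)$ consists of the coinvariants of $\Lambda$ under the monodromy of $\wt X_b$ \cite[\S4.10]{Ngo}. The monodromy group contains a Coxeter element $c$, and $\Lambda/(1-c)\Lambda=\Omega$. So the orbit has exactly one component in each component of $\cM_G$.
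\end{proof}

\sss{Abel--Jacobi maps}
For $\la\in\Lambda$ and $\wt x\in\wt X_b^\circ$, let $\AJ_\la(\wt x)\in\cP_b$ be the torsor which acts by the Hecke modification of type $\la$ at $\wt x$. For general $b$, the fiber $\cM_b$ is a torsor under the abelian variety $\cP_b^\circ$. In that case $\AJ_\la$ extends to the smooth curve $\wt X_b$.

\begin{lemma}\label{l:AJ}
For general $b$, the curve $\wt X_b$ is connected and the map
\[
\AJ^*:\Pic^0(\cM_b)\to\Hom(\Lambda,\Pic^0(\wt X_b))
\]
is injective. If $\la\ne0$ is in the coroot lattice, then $\AJ_\la(\wt X_b)$ generates $\cP_b^\circ$.
\end{lemma}
\begin{proof}
The discriminant is monic in $f_r$. So a general line in the direction of $f_r$ meets it transversally and has full monodromy $W$. By \eqref{eq:inv}, $X$ is a double cover of such a line, branched away from the discriminant. Hence $\wt X_b$ is connected, and every conjugacy class of reflections occurs as a local monodromy.

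Let $j:X_b^\circ\to\PP^1$ be the inclusion, and let $\underline\Lambda$ be the local system on $X_b^\circ$ defined by $\Lambda$. The exponential sequence of $J_b$ presents $H_1(\cP_b^\circ,\ZZ)$ as a quotient of $H^1(\PP^1,j_*\underline\Lambda)$. In these terms $\AJ$ induces the trace map from $H^1(\wt X_b,\ZZ)\ot\Lambda$.

Put $A=\Hom(\Lambda,U(1))$. By Poincar\'e duality, $\Pic^0(\cM_b)$ embeds into the group of classes in $H^1(X_b^\circ,\underline A)$ that vanish around every puncture, and $\AJ^*$ is pullback to $\wt X_b^\circ$. An element of the kernel is therefore given by a cocycle $u:W\to A$ with $u(s)\in(1-s)A$ for each reflection $s$. For a simple reflection, $(1-s_i)a$ depends only on $a(\alpha_i^\vee)$. The simple coroots are linearly independent, so some $a\in A$ satisfies $u(s_i)=(1-s_i)a$ for all $i$. Thus $u$ is a coboundary.

The last assertion follows because $\AJ_\la(\wt X_b)=\AJ_{w\la}(\wt X_b)$ for $w\in W$, and $W\la$ spans $\Lambda_{\mathbb Q}$.
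\end{proof}

\subsection{The sheaf of algebras $\cD$}

Let $\vartheta$ be the line bundle of critical level on $\cY^0$. Let $Q_J$ be the quotient of the ring of differential operators on $L_J$, twisted by $\vartheta$, by the left ideal imposing $(\psi_0,\psi_\infty)$-equivariance. Set
\[
\cD(U_J)=Q_J^{N_J^-\times N_J}.
\]
This is the bi-Whittaker algebra of $L_J$ studied in \cite{Gin}. The twist does not change it, since $\vartheta$ has finite order on $L_J$. These algebras glue to a quasi-coherent sheaf of algebras $\cD$ on $\PP$, with $\cD|_T=D_T$. Fix an ample line bundle $\cO(1)$ on $\PP$.

\begin{prop}\label{p:skryabin}
The category $\cC^0$ is the derived category of quasi-coherent $\cD$-modules. Its compact objects are the bounded coherent complexes, and it is generated by the modules $\cD\ot_\cO\cO(n)$.

For a suitable integer $m$, the construction of $\cD$ makes sense over any $\ZZ[1/m]$-algebra over which $\psi_0,\psi_\infty$ are defined and generic. It commutes with base change, and $\cD(U_J)$-modules are equivalent to equivariant $D$-modules on $L_J$.
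\end{prop}
\begin{proof}
Skryabin's theorem \cite[\S6]{GG} says that taking invariants is exact and conservative on Whittaker modules over a reductive Lie algebra. Its proof uses only Kostant's slice. It therefore works over $\ZZ[1/m]$, with group cohomology in place of Lie algebra cohomology.

Apply it to $L_J\times L_J$ acting on $L_J$. We find that $Q_J$ is a compact projective generator of the category of equivariant $D$-modules, and that its invariants commute with base change. No nonzero object of $\cC^0$ is supported outside $\BB$, so the equivalences for the various $J$ glue to the first assertion. Finally, $\cD(U_J)$ is noetherian by Lemma \ref{l:order} below, and it inherits finite global dimension from $D(L_J)$.
\end{proof}

\begin{lemma}\label{l:order}
The map $\cD(U_J)\to D(T)$ is injective. For the filtration by order of differential operators,
\begin{equation}\label{eq:gr}
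\cO(U_J)\ot\CC[\frt^*]^W\subset\gr\cD(U_J)\subset\cO(U_J)\ot\CC[\frt^*].
\end{equation}
The same inclusions hold for $\cO(\cT_J)\subset\cO(T\times\frt^*)$, filtered by degree in $\xi$. In particular, these graded rings are finite over the left side of \eqref{eq:gr}.
\end{lemma}
\begin{proof}
For the Kazhdan filtration, $\cD(U_J)$ has associated graded ring $\cO(\cT_J)$ \cite{Gin}. So it is a domain and embeds in its localization $D(T)$. The center of the enveloping algebra of $L_J$ supplies every $W_J$-invariant polynomial in $\xi$ as a symbol. This gives the first inclusion.

Since $U_J$ is normal, it suffices to prove the second inclusion when $|J|=1$. Up to a central isogeny and a torus factor, we may then assume $L_J=\mathrm{SL}_2$. Here $\cO(\cT_J)=\CC[a,x,y]/(y^2+ax^2+1)$ \cite[\S2.7]{JY}, where $x$ is the coordinate on $U_J$. Its quantization has the basis $x^iC^j$, $x^i[C,x]C^j$, where $C$ is the Casimir. The symbols of these elements are nonzero multiples of $x^i\xi^{2j}$ and $x^{i+1}\xi^{2j+1}$. They are linearly independent, so they span the associated graded ring. The commutative case is identical.
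\end{proof}

\begin{defn}
A $\cD$-module is \emph{finite} if it is coherent over $\cO_\PP$. Its \emph{rank} is its rank over $\cO_T$. For a variety $S$, a module over $\cD\bt\cO_S$ or over $\cD\bt D_X\bt\cO_S$ is finite if it is coherent over the structure sheaf of $\PP\times S$ or of $\PP\times X\times S$, respectively.
\end{defn}

If $\cG$ is compact and $\cF$ is finite over $\cD\bt\cO_S$, then $\RHom_\cD(\cG,\cF)$ is a bounded coherent complex on $S$. Indeed, for the generators of Proposition \ref{p:skryabin} this complex is $R\Gamma(\PP,\cF(-n))$.

\sss{The Toda equations}\label{sss:toda}
By the theorem of Feigin and Frenkel \cite{FF}, the center at the critical level contains elements $S_i$, invariant under loop rotation, whose symbols are the constant terms of the $f_i$. Acting at $0$, they give commuting global sections $S_1,\dots,S_r$ of $\cD$ with symbols $f_i(\xi)$. These are the quantum affine Toda Hamiltonians of \cite{Et}. By Lemma \ref{l:order}, for $E\in\mathbb A^r$ the module
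\[
\cF_E=\cD\Big/\sum_i\cD\,(S_i-E_i)
\]
is finite of rank $|W|$.

\subsection{The stack of connections}

Let $\wt\cL$ classify $\dG$-bundles on $\PP^1$ with pro-unipotent Iwahori level structures at $0$ and $\infty$, together with a connection on $X$. We require the connection to lie in $\nabla_0+(\Lie\bI_0^\vee)\,dt/t$ at $0$, and similarly at $\infty$.

The group $\bI_0^{\vee,+}$ acts simply transitively on this set of formal connections. This is the usual Drinfeld--Sokolov argument in the principal grading. Bracketing with $\psi_0^\vee$ removes every term outside its centralizer. The centralizer has no part of degree zero, so the derivative removes the remaining terms.

The automorphism group of $\nabla_0$ is the group of fixed points of a Coxeter element on $T^\vee$, which is $Z$. Hence $\wt\cL$ classifies connections together with formal isomorphisms to $\nabla_0$ and $\nabla_\infty$. Consequently
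\[
\Loc=[\wt\cL/Z\times Z]=\cL\times BZ,\qquad\cL=\wt\cL/(1\times Z).
\]
The map $\wt\cL\to\cL$ is a $Z$-torsor, and $\cL$ carries a universal connection. We use the superscript $\vee$ for the objects of \cite{JY} attached to $\dG$.

\begin{lemma}\label{l:L}
The space $\wt\cL$ is a smooth irreducible variety of dimension $2r$. It has an affine map to $\PP^\vee$, and the preimage $\wt\cL_J$ of $U_J^\vee$ is isomorphic to $\cT_J^\vee$. For different $J$, these isomorphisms differ on $\cT^\vee_\varnothing$ by translations in $\xi$.
\end{lemma}
\begin{proof}
By the Birkhoff decomposition, a bundle with level structures has a logarithmic connection whose residues lie in the Cartan subalgebra. Subtracting it identifies the allowed connections with Higgs fields. So $\wt\cL$ lies over $\BB^\vee$.

Choose a point $x_J$ in the facet of the alcove labelled by $J$. The connection $d+x_J\,dt/t$ commutes with $L_J^\vee\subset\dG[t,t^{-1}]$. Subtracting it gives the identification over all of $\cY_J^\vee$.
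\end{proof}

\begin{lemma}\label{l:slope}
Suppose a formal $\dG$-connection is irregular of slope at most $1/h$. Then it is isomorphic to $d+c\psi_0^\vee$ for a nonzero scalar $c$. Its automorphism group is $Z$, and it has no reduction to a proper parabolic subgroup.
\end{lemma}
\begin{proof}
This is known \cite{KS}; we recall the reason. In the Levelt--Turrittin normal form, the leading term is an eigenvector of some $w\in W$. The order of the eigenvalue is the denominator of the slope. By \cite{Spr} this order is at most $h$. When it equals $h$, the eigenvector is regular and $w$ is a Coxeter element. The tame part is then unique, because $1-w$ is surjective on $T^\vee$.
\end{proof}

\section{Reduction modulo $p$}\label{s:modp}

In this section we compute the $p$-supports of finite modules and of their Hecke transforms.

\subsection{Finite modules}

\sss{Conventions}
Let $k_0\supset\CC$ be algebraically closed. Any finite amount of data over $k_0$ is defined over a finitely generated subring $R$. A statement holds \emph{for almost all $k$} if, after enlarging $R$, it holds for every homomorphism $R\to k=\overline{\mathbb F}_p$. A prime denotes Frobenius twist.

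By Lemma \ref{l:order}, all our filtered algebras have finitely generated commutative associated graded rings. So generic freeness applies to the graded pieces of any good filtration. It follows that cohomology of coherent complexes and proper direct images commute with reduction for almost all $k$. The same is true of the associated graded rings in \eqref{eq:gr}.

\sss{Twisted sheaves}
For a smooth $k$-variety $Y$, the ring $D_Y$ is an Azumaya algebra on $T^*Y'$. The support of a module in $T^*Y'$ is called its $p$-support. For a morphism $Y_1\to Y_2$, the transfer bimodule is a Morita equivalence between the pullbacks of $D_{Y_1}$ and $D_{Y_2}$ to $Y_1'\times_{Y_2'}T^*Y_2'$ \cite[\S3]{BB}. Thus inverse and direct images are computed by pull-push along cotangent correspondences.

Hamiltonian reduction for a free action preserves the Azumaya property \cite[\S3]{BFG}. So $\cD_k$ is an Azumaya algebra of rank $p^{2r}$ on $\cM'$. We call its modules \emph{twisted sheaves}, and we normalize ranks so that a splitting module has rank one.

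The Hitchin functions $b_i$ on $\cM'$ are central sections of $\cD_k$. They have order $pd_i$ and symbol $f_i(\xi)^p$.

On the spectral side, apply $f_i$ to the $p$-curvature of the universal connection along $t\partial_t$. Let $b_i^\vee\in\cO(\cL_k)$ be the constant term of the resulting Laurent polynomial. On $\wt\cL_\varnothing$ the connection is $d+\xi\,dt/t$ plus terms independent of $\xi$. So $b_i^\vee$ also has degree $pd_i$ and symbol $f_i(\xi)^p$. By Lemma \ref{l:order}, the map $\wt\cL_k\to\PP^\vee\times\cA'$ is finite. Hence
\begin{equation}\label{eq:bvee}
b^\vee:\cL_k\to\cA'\quad\text{is proper.}
\end{equation}

\begin{lemma}\label{l:criterion}
A coherent $\cD\bt\cO_S$-module $N$ is finite if and only if, for almost all $k$, the support of $N_k$ is finite over $\PP'\times S_k$. The same holds for $\cD\bt D_X\bt\cO_S$-modules, with $\PP'\times X'\times S_k$.
\end{lemma}
\begin{proof}
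Choose a good filtration for the order filtration, with functions in degree zero. Then $N$ is finite if and only if $\gr_nN=0$ for $n\gg0$. By generic freeness this is equivalent to the same condition for $N_k$.
\end{proof}

\begin{prop}\label{p:finite}
Let $\cF\ne0$ be a finite module over $k_0$.
\begin{enumerate}
\item $\cF$ is holonomic. For almost all $k$, the twisted sheaf $\cF_k$ is Cohen--Macaulay of dimension $r$, and its support is a finite union of Hitchin fibers.
\item The rank of $\cF$ is a positive multiple of $|W|$. In particular, finite modules have finite length.
\item Suppose the rank is $|W|$. Then $\cF$ is simple, and $\cF_k$ is a twisted sheaf of rank one on a single fiber $\cM_b$. Moreover, $\RHom(\delta,\cF)$ is a line placed in degree $r$.
\item If $\cG$ is finite, then $\Ext^i(\cF,\cG)=0$ unless $0\le i\le2r$.
\end{enumerate}
\end{prop}
\begin{proof}
The support of $\cF_k$ is finite over $\PP'$. It is therefore proper, and lies in finitely many Hitchin fibers. The corresponding $D$-module on $L_J$ then has $p$-support of dimension at most $\dim L_J$. For almost all $k$, this is also the dimension of its characteristic variety \cite{Bit}. So $\cF$ is holonomic.

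The dual of $\cF$ is thus concentrated in one degree, and this persists modulo $p$. Hence $\cF_k$ is Cohen--Macaulay of pure dimension $r$. Lemma \ref{l:integral} now gives (1).

Each fiber has degree $|W|$ over $T'$. So the rank of $\cF$ is $|W|$ times the total multiplicity of $\cF_k$. This proves (2) and the first two assertions of (3).

The reduction of $\delta$ is a twisted line bundle on $\Sigma'$. This section meets $\cM_b$ transversally at one smooth point, where $\cF_k$ is locally free on $\cM_b$. This proves the rest of (3). Part (4) holds because $\cM'$ is smooth of dimension $2r$.
\end{proof}

By generic freeness, for a flat finite family over $S$ these conclusions hold at general points of $S_k$.

\subsection{Hecke functors}

\sss{Resolved Hecke functors}
Let $\la$ be dominant, and let $\Wt(\la)$ be the set of weights of $V_\la$. Choose a resolution of the Schubert variety $\mathrm{Gr}_{\le\la}$ which is equivariant under arcs and changes of coordinate, and is an isomorphism over the open orbit. It gives a correspondence $\cH$ with smooth projective maps
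\[
u:\cH\to\cY\times X,\qquad(v,x):\cH\to\cY\times X.
\]
Put $\wt H_\la=u_+v^*$, with the shift that makes $v^*$ exact. By the decomposition theorem, $\wt H_\la$ is the direct sum of $H_{V_\la}$ and of shifts of $H_{V_\mu}$ with $\mu<\la$. The functor $\wt H_\la$ also makes sense over $k$.

We now work over $k$, with cameral covers of $X'$. A coweight $\mu$ defines a map $\mu:\wt X_b^\circ\to T^*X'$, whose image we call the \emph{$\mu$-sheet}. We orient the Hecke correspondence so that no sign appears in the next statement.

\begin{prop}\label{p:hecke}
Let $M$ be a coherent twisted sheaf supported on $\cM_b$.
\begin{enumerate}
\item The support of $\wt H_\la(M)$ lies over $b$, and is finite over $\cM_G'\times X'$.
\item Over $X_b^\circ$, the complex $\wt H_\la(M)$ is a direct sum indexed by the $W$-orbits of weights $\mu\in\Wt(\la)$. The summand of $\mu$ is supported on the $\mu$-sheet.
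\item The summand of $\la$ is concentrated in degree zero. Up to a Morita equivalence independent of $M$, it is the direct image of $t_\la^*M$. Here $t_\la$ is translation by $\AJ_\la(\wt x)$, for $\wt x\in\wt X_b^\circ/W_\la$, and we map this curve to the $\la$-sheet.
\end{enumerate}
Statement (1) also holds for families of twisted sheaves parametrized by a variety $S_k\to\cA'$.
\end{prop}
\begin{proof}
The complex $\wt H_\la(M)$ is computed by pull-push along
\[
\cR=\{(z,\ph_1,\xi,\ph_2):\ z\in\cH',\ u^*(\ph_1,\xi)=v^*\ph_2\}.
\]
The point $z$ determines a modification from $E_1$ to $E_2$ at a point $x$. Evaluate the equation on the tangent vectors that reglue both bundles at another point. This shows that $\ph_1=\ph_2$ away from $x$, so the Hitchin invariants agree. Since $u$ is smooth, $(\ph_1,\xi)$ is determined by $(z,\ph_2)$. Thus $\cR$ is proper over $\cM_G'\times X'$, which proves (1).

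Suppose $x\in X_b^\circ$, and diagonalize $\ph_1$ near $x$. The modifications that keep it integral are the $(t-x)^\mu$, and each is a reduced point of the affine Springer fiber. Those lying in $\mathrm{Gr}_{\le\la}$ have $\mu\in\Wt(\la)$.

Now move $x$, keeping fixed both $E_1$ and the point of the resolution, expressed in the coordinate $t-x$. Evaluating the equation on this tangent vector gives
\[
\xi=\mathrm{Res}_{t=x}\frac{\langle\mu,\ph_1\rangle}{t-x}=\langle\mu,\ph_1(x)\rangle .
\]
This proves (2).

If $\mu\in W\la$, the resolution is an isomorphism near $(t-x)^\mu$. The equations of $\cR$ then consist of $\ph_1=\ph_2$ and the formula for $\xi$. So this part of $\cR$ is the graph of $t_\la$, and is \'etale over a component of $\cM'_G\times X'$. It is smooth of the expected dimension $2r+1$. The intersection defining it is therefore transversal, and (3) follows.
\end{proof}

\sss{A filtration by external products}\label{sss:kunneth}
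Let $N$ be a finite $\cD\bt D_X$-module over $k_0$. For compact $\cG$, the sheaves $\Ext^i_\cD(\cG,N)$ on $X$ are coherent and carry connections. So they are vector bundles and commute with base change. In particular $N$ is flat over $X$.

Take $\cG$ to be a simple submodule of the fiber of $N$ at $t=1$. Then $\cG\bt\Hom_\cD(\cG,N)\to N$ is injective, since it is injective on that fiber. By induction on length, $N$ is an iterated extension of modules $\cG\bt\cE$, with $\cG$ finite and $\cE$ a connection on $X$. We call these $\cE$ the \emph{connections occurring in $N$}.

\begin{cor}\label{c:hecke}
Let $\cF\ne0$ be finite over $k_0$.
\begin{enumerate}
\item $H_V(\cF)$ has finite cohomology for every $V$.
\item At each of $0$ and $\infty$, every connection occurring in this cohomology has slopes at most $1/h$. For some $V$, one of them is irregular at that point.
\item If $V$ is minuscule, then $H_V(\cF)$ is concentrated in degree zero. Its fibers over $X$ have rank $\dim V\cdot\operatorname{rank}\cF$.
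\end{enumerate}
\end{cor}
\begin{proof}
Part (1) follows from Proposition \ref{p:hecke}(1) and Lemma \ref{l:criterion}.

After a ramified pullback and a gauge transformation, an irregular connection has the form $t\partial_t+t^{-m}(A+O(t))$ with $A$ not nilpotent. Its $p$-curvature is
\begin{equation}\label{eq:pcurv}
t^{-pm}(A^p+O(t)).
\end{equation}
A regular singular connection has bounded $p$-curvature. So for almost all $k$, the largest slope of a connection is the growth rate of its $p$-support. By \eqref{eq:inv}, every sheet grows with exponent at most $1/h$. For $\la\neq0$, some branch of the $\la$-sheet grows with exponent exactly $1/h$. Hence (2) follows from Proposition \ref{p:hecke}(2),(3).

For minuscule $V$ only the summand of $\la$ is present. So the other cohomology modules vanish over a dense open subset of $X'$. By \S\ref{sss:kunneth} they vanish identically. Counting multiplicities gives the rank.
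\end{proof}

\section{Simple finite modules are eigensheaves}\label{s:eigen}

In this section we attach a Langlands parameter to every simple finite module. We work over $k_0$.

\subsection{Monodromy of Hecke functors}

Let $\mathsf T$ be the homotopy category of bounded complexes with finite cohomology, on all components of $\cY$. It is idempotent complete and has finite-dimensional Hom spaces. Let $\pi$ be the Tannakian group of the category of connections on $X$, with base point $t=1$. Write $H_{V,1}$ for the fiber of $H_V$ at $t=1$. These functors give an action of $\Rep(\dG)$ on $\mathsf T$.

For $\cF,\cG\in\mathsf T$, the space $\Hom(\cG,H_{V,1}\cF)$ is the fiber of a connection on $X$. It is therefore a representation of $\pi$. By Yoneda's lemma, each $\gamma\in\pi(k_0)$ defines an automorphism $\gamma_V$ of the functor $H_{V,1}$.

The same construction applies to Hecke functors at $n$ points. By \S\ref{sss:kunneth}, the connections on $X^n$ that arise are iterated extensions of external products. By the K\"unneth formula they are representations of $\pi^n$. Fusion then gives two properties:
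\begin{enumerate}
\item[(a)] $\gamma_V$ is natural in $V$, and $\gamma_{V\ot V'}=\gamma_V\gamma_{V'}$ on $H_{V,1}H_{V',1}$.
\item[(b)] The commutativity isomorphism $H_{V,1}H_{V',1}\cong H_{V',1}H_{V,1}$ intertwines the action of $\gamma_V$ on the two sides.
\end{enumerate}

\subsection{The eigenvalue}

\begin{theorem}\label{th:eigen}
Let $\cF\in\cC^0$ be a simple finite module over $k_0$.
\begin{enumerate}
\item There is a $\dG$-connection $\s$ on $X$, of slope $1/h$ at $0$ and $\infty$, and a Hecke eigensheaf $\bigoplus_\om\cF^\om$ with eigenvalue $\s$ such that $\cF^0=\cF$. Each $\cF^\om$ is a finite module of the same rank as $\cF$.
\item The isomorphism class of $\s$ is determined by $\cF$. Once $\s$ is chosen within this class, the eigensheaf is canonical.
\item If two simple finite modules have non-isomorphic eigenvalues, then all Ext groups between them vanish.
\end{enumerate}
\end{theorem}
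\begin{proof}
Put
\[
\cB=\bigoplus_{V\text{ irreducible}}\Hom(\cF,H_{V,1}\cF)\ot V^* .
\]
Composition makes $\cB$ an algebra with a $\dG$-action. We have
\begin{equation}\label{eq:B}
\Hom(H_{V,1}\cF,H_{V',1}\cF)=(\Hom(V,V')\ot\cB)^{\dG},
\end{equation}
and $\cB^{\dG}=\End(\cF)=k_0$.

By \eqref{eq:B}, $\gamma_V$ is a matrix with entries in $\cB$. These entries are central, by (b) and the naturality of $\gamma_V$. Let $B\subset\cB$ be the subalgebra they generate. It is stable under $\dG$. It is finitely generated, because for a faithful $V$ the entries lie in a finite-dimensional space. By (a), the matrices $\gamma_V$ define an equivariant family of homomorphisms $\pi\to\dG$ parametrized by $\Spec B$.

Let $\s$ be the homomorphism at any $k_0$-point of $\Spec B$. The matrix coefficients of $V_\s$ are matrix coefficients of the representation of $\pi$ on $\Hom(H_{V,1}\cF,H_{V,1}\cF)$. So by Corollary \ref{c:hecke}(2), $\s$ has slope at most $1/h$ at $0$ and $\infty$.

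On the other hand, the characteristic polynomial of the matrix $\gamma_V$ has coefficients in $B^{\dG}=k_0$. It therefore equals the characteristic polynomial of $\s(\gamma)$ on $V$. By the Cayley--Hamilton theorem, it annihilates the endomorphism $\gamma_V$ of $H_{V,1}\cF$. Suppose $\s$ were regular singular at $0$ or at $\infty$. Then the exponential torus of that point would act unipotently, hence trivially, on every $H_{V,1}\cF$. This contradicts Corollary \ref{c:hecke}(2).

By Lemma \ref{l:slope}, $\s$ has slope $1/h$ at both points, is irreducible, and has centralizer $Z$. So $\dG/Z$ acts on $\Spec B$ with trivial stabilizers. Luna's slice theorem and the equality $B^{\dG}=k_0$ show that $\Spec B$ is a torsor under $\dG/Z$.

Fix a point of this torsor, with homomorphism $\s$. Equivariant vector bundles on $\Spec B$ are then representations of $Z$. By \eqref{eq:B} and idempotent completeness, $V\ot B\mapsto H_{V,1}\cF$ extends to a $\Rep(\dG)$-linear functor $\Rep(Z)\to\mathsf T$. Let $\cF^\om$ be the image of the character $\om$. If $V$ has central character $[V]$, we obtain isomorphisms
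\[
H_{V,1}\cF^\om\cong\cF^{\om+[V]}\ot V .
\]
They are compatible with tensor products, and $\pi$ acts on the right side through $\s$.

Every nonzero $\om$ is the central character of a minuscule representation. So Corollary \ref{c:hecke}(3) shows that $\cF^\om$ is a module of the same rank as $\cF$. Adjunction gives $\End(\cF^\om)=k_0$. By \S\ref{sss:kunneth} it follows that
\[
H_V\cF^\om\cong\cF^{\om+[V]}\bt V_\s .
\]
This proves (1). The only choice was a point of the torsor, and that point is determined by $\s$. This proves (2).

For $f\in\cO((\dG)^n)^{\dG}$ and $\gamma_1,\dots,\gamma_n\in\pi(k_0)$, evaluating $f$ on the matrices of the $\gamma_i$ defines an endomorphism of any object of $\mathsf T$. This excursion operator is natural and commutes with shifts. It acts on $\cF$ by $f(\s(\gamma_1),\dots,\s(\gamma_n))$. Such functions separate conjugacy classes of irreducible homomorphisms \cite[\S11]{La}, which proves (3).
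\end{proof}

\section{The universal eigensheaf}\label{s:kernel}

The goal of this section is the following statement.

\begin{theorem}\label{th:kernel}
There are finite modules $\cK^\om$ over $\cD\bt\cO_\cL$, flat over $\cL$ and with fibers of rank $|W|$, with these properties.
\begin{enumerate}
\item $\cK=\bigoplus_\om\cK^\om$ is a Hecke eigensheaf whose eigenvalue is the universal connection on $\cL$.
\item $\RHom(\delta,\cK^0)\cong\cO_\cL[-r]$.
\item For almost all $k$, the support of $\cK^0_k$ lies in $\cM'\times_{\cA'}\cL_k$ and maps onto $\cM'$.
\end{enumerate}
\end{theorem}

\subsection{The moduli space of finite modules}

Consider flat families of finite $\cD_R$-modules of rank $|W|$ whose fibers have only scalar endomorphisms. They form an algebraic stack locally of finite type over $R$. Indeed, $\cD$ is generated by a coherent sub-bimodule $\cD_{\le m}$. A module structure on a sheaf $\cF$ is a map $\cD_{\le m}\ot_\cO\cF\to\cF$ satisfying closed conditions. This stack is a $\Gm$-gerbe over an algebraic space $M$.

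In characteristic zero, all these modules are simple by Proposition \ref{p:finite}. Over a discrete valuation ring, two stable lattices with simple reductions are homothetic. Hence $M_\CC$ is separated. The line $\RHom(\delta,\cF)[r]$ has weight one under scalars, so it trivializes the gerbe. Thus $M_\CC$ carries a universal family, normalized so that this line is trivial.

In characteristic $p$, the center of $\cD_k$ acts by scalars on the points of $M_k$. This defines a map $b:M_k\to\cA'$.

\begin{lemma}\label{l:component}
There is an irreducible component $M_0$ of $M_\CC$ with $\dim M_0\ge2r$ such that $b:M_{0,k}\to\cA'$ is dominant for almost all $k$.
\end{lemma}
\begin{proof}
Consider the modules $\cF_E$ of \S\ref{sss:toda}, for $E$ in a dense open subset of $\mathbb A^r$. Since the Hitchin map is proper, $\Gamma(\PP,\cD_k)$ is finite over $k[b_1,\dots,b_r]$. So each $S_i$ is integral over this ring. Applying an integral equation to the generator of $\cF_E$ shows that $E\mapsto b(\cF_E)$ has finite fibers. It is therefore dominant.

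For general $E$, the module $\cF_{E,k}$ is then a twisted line bundle on a smooth fiber $\cM_b$. Tensor it with the elements of $\Pic^0(\cM_b)$, and let $E$ vary. We obtain an irreducible variety of dimension $2r$ that maps to $M_k$ with finite fibers. So $M_k$ has dimension at least $2r$ at a general $\cF_E$. Fiber dimension is constructible, so the same holds over $\CC$. Let $M_0$ be a component of dimension at least $2r$ through the generic $\cF_E$.
\end{proof}

We give $M_0$ its reduced structure.

\subsection{The generic eigenvalue}

\begin{prop}\label{p:birational}
Taking the eigenvalue defines a birational map $e:M_0\dashrightarrow\cL$. For almost all $k$ we have $b^\vee\circ e=b$.
\end{prop}
\begin{proof}
Fix a regular dominant $\la_0$ in the coroot lattice which is not fixed by any nontrivial diagram automorphism. A linear automorphism of $\Lambda_{\mathbb Q}$ preserving $\Wt(\la_0)$ preserves the coroots, since these are the steps along the edges of the weight polytope. By the choice of $\la_0$, it lies in $W$.

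Apply Theorem \ref{th:eigen} at the geometric generic point of $M_0$. Choose a smooth variety $S$, generically finite and dominant over $M_0$, over which the eigenvalue $\s$ and the eigensheaf are defined. We may also assume that the Hecke isomorphisms for $\la_0$ and for the fundamental coweights are defined over $S$. Let $s\in S_k$ be general, and put $b=b(s)$. By Lemma \ref{l:component}, $b$ is a general point of $\cA'$. By Proposition \ref{p:finite}, $\cF_s$ is a twisted line bundle on $\cM_b$.

\emph{Step 1: the $p$-curvature.} Fix a general point $x\in X'$. Let $y\in\frt^*$ represent the value of $b$ at $x$. Let $z\in\frt^\vee=\frt^*$ represent the semisimple part of the $p$-curvature of $\s_s$ there. The point $y$ is general in $\frt^*$, so distinct weights take distinct values on it.

Apply Proposition \ref{p:hecke} to $\la_0$ and to the smaller dominant weights. The $p$-support of $H_{V_{\la_0}}\cF_s$ contains the $\la_0$-sheet and lies in the union of all the weight sheets. The eigenproperty therefore gives
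\[
\{\mu(y):\mu\in W\la_0\}\subset\{\mu(z):\mu\in\Wt(\la_0)\}\subset\{\mu(y):\mu\in\Wt(\la_0)\}.
\]
So there is a map $g:\Wt(\la_0)\to\Wt(\la_0)$ with $\mu(z)=g(\mu)(y)$. Since $y$ is general and $p$ is large, $g$ respects a generating set of linear relations among the weights. It thus extends to a linear endomorphism of $\Lambda_{\mathbb Q}$. Its image contains $W\la_0$, so it is invertible and permutes $\Wt(\la_0)$. Hence $g\in W$ and $z\in Wy$.

We conclude that the invariants of the $p$-curvature of $\s_s$ are given by the Frobenius twist of \eqref{eq:inv}, with parameter $b$.

\emph{Step 2: the formal type.} By Lemma \ref{l:slope}, $\s$ is isomorphic at $0$ to $d+c\psi_0^\vee$. Compare the leading terms of $f_r$ using \eqref{eq:pcurv} and Step 1. We get $c^{hp}=1$ for almost all $k$, so $c^h=1$. Thus $\s$ is isomorphic to $\nabla_0$ at $0$, and likewise to $\nabla_\infty$ at $\infty$.

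So $\s$ defines a geometric point of $\cL$. This point depends only on $\cF$, so it is rational over $\CC(M_0)$. This defines $e$, and Step 1 gives $b^\vee\circ e=b$. By Theorem \ref{th:eigen}(2), the eigensheaf also descends to $\CC(M_0)$. We may therefore take $S$ to be open in $M_0$.

\emph{Step 3: injectivity.} The fiber $S_b$ has dimension at least $r$, and injects into the scheme of twisted line bundles on $\cM_b$. That scheme is a union of torsors under $\Pic^0(\cM_b)$, which has dimension $r$. Hence $\dim S=2r$. Moreover, each irreducible component of $S_b$ is dense in one of these torsors, and different components lie in different torsors.

Let $\la$ be $\la_0$ or a fundamental coweight, with class $\om\in\Omega$. Choose a dense open $\Gamma\subset\wt X_b^\circ$ whose image is a smooth part of the $\la$-sheet, disjoint from the other sheets. Let $\ell_\la(\s_s)$ be the twisted line bundle on $\Gamma$ defined by $(V_\la)_{\s_s}$. By Proposition \ref{p:hecke}(3), up to a fixed Morita equivalence,
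\begin{equation}\label{eq:translate}
t_\la^*\cF_s\cong\cF_s^\om\bt\ell_\la(\s_s).
\end{equation}
This holds in families over $S_b$.

Suppose $e(s)=e(s')$, and write $\cF_{s'}=\cF_s\ot\cN$. Taking $\la=\la_0$ in \eqref{eq:translate} shows that $\cN$ is invariant under translation by $\AJ_{\la_0}(\Gamma)$. By Lemma \ref{l:AJ}, $\cN\in\Pic^0(\cM_b)$. So $s'$ lies in the same component $O$ of $S_b$ as $s$.

Now let $s'$ vary in $O$, and write $\cF_{s'}=\cF_s\ot\cN_{s'}$. Restrict \eqref{eq:translate} to the product of a point of the Hitchin fiber with $\Gamma$. Up to a line bundle on $O$, we get an isomorphism on $O\times\Gamma$
\[
\AJ_\la^*\cN_{s'}\cong\ell_\la(e(s'))\ot\ell_\la(e(s))^{-1}.
\]
Let $Y$ be a smooth dense open subset of $e(O)$. The right side is pulled back from $Y\times\Gamma$. Extend it to a line bundle on $Y\times\wt X_b$, which defines a map $g_\la:Y\to\Pic(\wt X_b)$. Two extensions from $\Gamma$ to $\wt X_b$ over an irreducible base differ by a constant divisor. Hence on $e^{-1}(Y)\cap O$, the maps $g_\la\circ e$ and $s'\mapsto\AJ_\la^*\cN_{s'}$ differ by a constant.

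The fundamental coweights generate $\Lambda$. So Lemma \ref{l:AJ}, which persists for almost all $k$, shows that $e$ is injective on $e^{-1}(Y)\cap O$.

Thus $e$ is generically injective on points for almost all $k$, and hence over $\CC$. Since $\cL$ is irreducible of dimension $2r$, the map $e$ is birational.
\end{proof}

\subsection{Extension to a flat family}

\begin{lemma}\label{l:complete}
A flat family of simple finite modules over a connected projective complex variety $Y$ has isomorphic fibers.
\end{lemma}
\begin{proof}
Let $\cF$ be the family, and let $\cN$ be a sufficiently ample line bundle on $Y$. The direct image of $\cF\ot\cN$ to $\PP$ is a finite $\cD$-module which surjects onto every fiber of $\cF$. It has finite length. So only finitely many isomorphism classes occur, and the map $Y\to M_\CC$ is constant.
\end{proof}

\begin{prop}\label{p:extend}
The map $e^{-1}$ extends to a morphism $\cL\to M_\CC$.
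\end{prop}
\begin{proof}
The universal family gives a finite module over the function field of $\cL$. Choose a coherent $\cD\bt\cO_\cL$-submodule $N$ which generates it.

We claim that $N$ is finite. Work over an affine open subset of $\cL$, and choose a nonzero function $f$ such that $N[1/f]$ is the given flat family. By generic freeness applied to $N/fN$, multiplication by $f$ is injective on $N_k$. So the support of $N_k$ is the closure of its part over a dense open subset of $\cL_k$. By Proposition \ref{p:birational}, the support lies in $\cM'\times_{\cA'}\cL_k$. This scheme is finite over $\PP'\times\cL_k$, so the claim follows from Lemma \ref{l:criterion}.

By flattening, there is a projective birational map $q:\widehat\cL\to\cL$ such that the quotient of $q^*N$ by its $\cO_{\widehat\cL}$-torsion is flat over $\widehat\cL$. The torsion is a $\cD$-submodule, so this quotient is a flat finite family. Its fibers have rank $|W|$, so they are simple. We obtain a morphism $\widehat\cL\to M_\CC$.

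The fibers of $q$ are connected because $\cL$ is normal. By Lemma \ref{l:complete}, the morphism is constant on them. Hence the image of $\widehat\cL$ in $\cL\times M_\CC$ is proper, birational and quasi-finite over $\cL$. By Zariski's main theorem it is the graph of a morphism.
\end{proof}

\subsection{Proof of Theorem \ref{th:kernel}}

Let $\cK^0$ be the pullback of the normalized universal family to $\cL$. Property (2) holds by construction.

Since $\cK_k^0$ is flat over $\cL_k$, its support is the closure of its generic part. It therefore lies in $\cM'\times_{\cA'}\cL_k$ and dominates $\cM'$. By \eqref{eq:bvee}, it maps onto $\cM'$. This proves (3).

It remains to extend the eigensheaf structure from the generic point of $\cL$. By Proposition \ref{p:hecke}(1), the complex $H_V\cK^0$ has finite cohomology. By Theorem \ref{th:eigen}, all its geometric fibers over $\cL$ lie in degree zero. So it is a flat family.

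\sss{Trivial central character}
Suppose $Z$ acts trivially on $V$, and put
\[
\cV'=\Hom_\cD(\cK^0,H_V\cK^0).
\]
By Theorem \ref{th:eigen}, the corresponding Hom spaces at the points of $\cL\times X$ all have dimension $\dim V$. The base is reduced, so $\cV'$ is a vector bundle which commutes with base change. The evaluation map $\cK^0\bt_\cL\cV'\to H_V\cK^0$ is then an isomorphism.

The functor $V\mapsto\cV'$ is a tensor functor. It defines a family of $\dG/Z$-connections over $\cL$. Over the generic point of $\cL$, this family is identified with the one induced by the universal connection. We claim that the identification is regular everywhere.

By Hartogs' theorem, it suffices to check this at the generic point of a divisor $D\times X$. Let $\varpi$ be a local equation of $D\subset\cL$. By the Cartan decomposition, in suitable trivializations the identification is $\varpi^\nu$ for a cocharacter $\nu$. Since $\partial_t\varpi=0$, the two connection forms are conjugate by $\varpi^\nu$. Both are integral. So modulo $\varpi$, the universal connection preserves the parabolic reduction defined by $\nu$. By Lemma \ref{l:slope} it has no proper reduction, so $\nu=0$. This proves $\cV'=\cV$.

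\sss{Other central characters}
Let $V,V'$ have the same central character $\om$. Write $\cV_1,\cV'_1$ for the fibers at $t=1$ of the associated universal bundles. The previous paragraph applies to $V^*\ot V'$, and adjunction gives
\[
\Hom_\cD(H_{V,1}\cK^0,H_{V',1}\cK^0)\cong\mathcal{H}om(\cV_1,\cV'_1).
\]
These isomorphisms are compatible with composition. By Morita theory there is a flat family $\cK^\om$ with $H_{V,1}\cK^0\cong\cK^\om\ot\cV_1$ for all such $V$, extending the generic one.

Consider the generic isomorphism $H_V\cK^0\cong\cK^\om\bt\cV$, and a divisor $D\subset\cL$. The leading polar term of this isomorphism along $D\times X$ is horizontal in the direction of $X$, and vanishes at $t=1$. So there is no pole. The same holds for the inverse. By flatness and Hartogs' theorem, the isomorphism extends over $\cL$.

Composing Hecke functors gives the isomorphisms for $H_V\cK^\om$. All compatibilities hold because they hold generically. \qed

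\section{Proof of the main theorems}\label{s:proof}

Define
\[
\Phi^0:\QCoh(\cL)\to\cC^0,\qquad\Phi^0(\cG)=R\Gamma(\cL,\cK^0\ot\cG).
\]
This functor has a continuous left adjoint $\Psi$. For compact $\cF$, the object $\Psi(\cF)$ is the dual of the perfect complex $\RHom_\cD(\cF,\cK^0)$. We will show that $\Phi^0$ is an equivalence.

\subsection{Full faithfulness}

The functor $\Psi\Phi^0$ is given by a perfect complex $\cE$ on $\cL\times\cL$. Its fiber at $(s,s')$ is dual to $\RHom(\cK^0_s,\cK^0_{s'})$. The counit is a map $\cE\to\cO_\Delta$.

By Theorem \ref{th:eigen}(3), $\cE$ is supported on the diagonal, which has codimension $2r$. By Proposition \ref{p:finite}(4), it is locally a complex of vector bundles in degrees $[-2r,0]$. The acyclicity lemma shows that $\cE$ is a Cohen--Macaulay sheaf. Its ordinary fibers along the diagonal are one-dimensional. So it is a line bundle on a thickening $\Delta'$ of the diagonal, and the counit is surjective.

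Over $\Delta'$, the universal homomorphism between the two pullbacks of $\cK^0$ is an isomorphism up to a line bundle. Thus $\Delta'\subset\cL\times_{M_\CC}\cL$. The map $\cL\to M_\CC$ is birational onto $M_0$, so $\Delta'$ is generically reduced. Being Cohen--Macaulay, it is reduced. Therefore $\cE\cong\cO_\Delta$, and $\Phi^0$ is fully faithful.

\subsection{Preservation of compact objects}

\begin{prop}\label{p:compact}
The functor $\Phi^0$ preserves compact objects.
\end{prop}
\begin{proof}
Pull $\cK^0$ back to $\wt\cL$, and let $N$ be its module of sections over $U_J\times\wt\cL_{J'}$. We claim that $N$ is finitely generated over $\cD(U_J)\ot\cO(U^\vee_{J'})$.

Give $\cD(U_J)\ot\cO(\wt\cL_{J'})$ the tensor product of the two filtrations in Lemma \ref{l:order}. Choose a good filtration on $N$. Write $\xi$ and $\xi^\vee$ for the fiber variables on the two factors.

By Theorem \ref{th:kernel}(3), a power of $b_i-b_i^\vee$ annihilates $N_k$. The symbol of this element is
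\[
f_i(\xi)^p-f_i(\xi^\vee)^p=\bigl(f_i(\xi)-f_i(\xi^\vee)\bigr)^p .
\]
So $f_i(\xi)-f_i(\xi^\vee)$ vanishes on the support of $\gr N_k$ for almost all $k$. It therefore vanishes on the support of $\gr N$.

By Lemma \ref{l:order}, the ring $\gr\cO(\wt\cL_{J'})$ is finite over $\cO(U^\vee_{J'})[f_1(\xi^\vee),\dots,f_r(\xi^\vee)]$. It follows that $\gr N$ is finitely generated over $\gr\cD(U_J)\ot\cO(U_{J'}^\vee)$. This proves the claim.

So the direct image of $\cK^0$ to $\PP\times\PP^\vee$ is coherent over $\cD\bt\cO_{\PP^\vee}$. Since $\wt\cL\to\PP^\vee$ is affine and $\wt\cL\to\cL$ is finite \'etale, $\QCoh(\cL)$ is compactly generated by the direct images of the line bundles pulled back from $\PP^\vee$. As $\PP^\vee$ is projective, $\Phi^0$ sends these generators to bounded coherent complexes.
\end{proof}

\subsection{Essential surjectivity}

Let $\cF\in\cC^0$ be compact, and let $\cQ$ be the cone of the unit $\cF\to\Phi^0\Psi\cF$. Then $\Psi\cQ=0$ by full faithfulness, and $\cQ$ is compact by Proposition \ref{p:compact}. We must show that $\cQ=0$. Because $\cQ$ is compact, it suffices to show that $\cQ_k=0$ for almost all $k$.

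The twisted sheaf $\cK^0_k$ has proper support over both $\cM'$ and $\cL_k$. So it defines adjoint functors $\Phi_k$ and $\Psi_k$ between the bounded derived categories of coherent sheaves on $\cL_k$ and of twisted sheaves on $\cM'$. The statements $\cE\cong\cO_\Delta$ and $\Psi\cQ=0$ concern perfect complexes, so they persist for almost all $k$. Thus $\Phi_k$ is fully faithful and $\Psi_k\cQ_k=0$.

Let $\cO_m$ be the simple twisted sheaf at a closed point $m\in\cM'$. Form the triangle
\[
\cQ'\to\cO_m\to\Phi_k\Psi_k\cO_m\to\cQ'[1].
\]
All its terms have proper support, and $\Psi_k\cQ'=0$. The canonical bundle of $\cM'$ is trivial. So Serre duality and adjunction give
\[
\Hom(\Phi_k\Psi_k\cO_m,\cQ'[1])\cong\Hom(\cQ'[1],\Phi_k\Psi_k\cO_m[2r])^*=0 .
\]
The triangle therefore splits. By Theorem \ref{th:kernel}(3), $\Psi_k\cO_m\ne0$. Since $\cO_m$ is indecomposable, it lies in the image of $\Phi_k$.

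It follows that $\RHom(\cQ_k,\cO_m)=0$ for every $m$, so $\cQ_k=0$. Hence $\Phi^0$ is an equivalence.

\subsection{End of the proofs}

\sss{Proof of Theorem \ref{th:main}}
Let $Z$ act on $\cK^\om$ through $\om^{-1}$. The Hecke isomorphisms are then $Z$-equivariant, and $\cK$ descends to $\Loc=\cL\times BZ$. Put
\[
\Phi(\cG)=R\Gamma(\Loc,\cK\ot\cG).
\]
Property (1) follows from Theorem \ref{th:kernel}(1).

The functor $\Phi$ sends the part of $\QCoh(\Loc)$ of weight $\om$ to $\cC^\om$. In weight zero it is the equivalence $\Phi^0$. Choose $V$ with central character $\om$. Then $\Phi$ intertwines $-\ot\cV_1$ with $H_{V,1}$, and likewise their adjoints, which are given by $V^*$. The trivial representation is a summand of $V\ot V^*$. So on both sides, every object of weight $\om$ is a summand of the transform of an object of weight zero. Hence $\Phi$ is an equivalence in every weight.

Theorem \ref{th:kernel}(2) says that $\Psi(\delta)\cong\cO_\cL[r]$, which gives property (2). Finally, $\Phi(\s_*\CC)=\bigoplus_\om\cK^\om_\s$. So property (3) follows from Theorem \ref{th:kernel} and Proposition \ref{p:finite}. \qed

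\sss{Proof of Theorem \ref{th:finite}}
Since $\cK^0$ is flat over $\cL$, the functor $\Phi^0$ is exact on sheaves of finite length. It sends the skyscraper at $s$ to the simple finite module $\cK^0_s$.

Conversely, let $\cF$ be simple and finite. By Theorem \ref{th:eigen}(3), the nonzero perfect complex $\Psi\cF$ is supported at a single point $s$. Its cohomology sheaves have finite length, and $\Phi^0\Psi\cF\cong\cF$ is simple. So $\Psi\cF$ is the skyscraper at $s$, and $\cF\cong\cK_s^0$. Every finite module has finite length, so the theorem follows. \qed

\end{document}
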